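\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\e{\varepsilon}
\def\cQ{\mathcal{Q}}
\def\cK{\mathcal{K}}
\def\cP{\mathcal{P}}
\def\cE{\mathcal{E}}
\def\cW{\mathcal{W}}
\def\cA{\mathcal{A}}
\def\cF{\mathcal{F}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Darcy's Law in Non-Periodic Porous Media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Darcy's law holds, with an algebraic rate, in every porous medium in $\R^2$ or $\R^3$ whose pores are uniformly small and uniformly connected. No periodicity, stationarity or separation of scales is assumed. For any $h$ not smaller than the pore scale there is a symmetric, uniformly elliptic permeability, constant on the cubes of a mesh of size $h$, for which the Stokes and Darcy flows differ by $O(h^\beta)$ in every bounded Lipschitz domain. A compactness argument gives a first permeability with a small error. This permeability is then corrected, one scale after another, so that the error is halved at each step. As consequences we obtain a De Giorgi--Nash estimate for the Stokes pressure and large-scale $W^{1,p}$ estimates for the velocity. We also show that the cell averages of the pressure satisfy an exact mean value property with positive weights.

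\medskip
\noindent{\it MR (2020) Subject Classification}: 35B27; 35Q35; 76S05; 76D07.
\end{abstract}

\section{Introduction}

This paper is concerned with the Dirichlet problem for the Stokes equations,
\begin{equation}\label{Stokes}
\left\{
\aligned
-\sigma^2\Delta u+\nabla\pi&=F,\quad \dv u=0&\quad&\text{in }\Omega_\sigma,\\
u&=0&\quad&\text{on }\partial\Omega_\sigma,
\endaligned
\right.
\end{equation}
where $\Omega_\sigma$ is the fluid part of a porous body $\Omega\subset\R^d$ and $\sigma$ is the pore scale. Throughout the paper $d=2$ or $3$. If the medium is periodic, $(u,\pi)$ is approximated as $\sigma\to0$ by the solution of Darcy's law,
\begin{equation}\label{Darcy}
U=K(F-\nabla P),\quad \dv U=0\quad\text{in }\Omega,\qquad U\cdot n=0\quad\text{on }\partial\Omega,
\end{equation}
with a constant permeability $K$ computed from a cell problem. We ask whether a medium without any such structure has a permeability, and how accurate \eqref{Darcy} can then be.

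Let $Q(x,r)$ be the open cube with center $x$ and side $r$, and let $kQ$ be the open cube concentric with $Q$ and $k$ times as large. Let $\cQ_t$ be the mesh of cubes $t(z+[0,1)^d)$, $z\in\Z^d$. We call an open set $\omega\subset\R^d$ a \emph{porous medium at scale $\sigma$}, with constant $M\ge3$, if the following two conditions hold.
\begin{itemize}
\item[(H1)] $\|v\|_{L^2}\le M\sigma\|\nabla v\|_{L^2}$ for all $v\in H^1_0(\omega)$.
\item[(H2)] For each $Q\in\cQ_\sigma$ we have $|\omega\cap Q|\ge|Q|/M$. Moreover, each $g\in L^2(\omega\cap3Q)$ with integral zero, extended by zero, is the divergence of some $v\in H^1_0(\omega\cap MQ;\R^d)$ with $\|\nabla v\|_{L^2}\le M\|g\|_{L^2}$.
\end{itemize}
The first condition says that the pores are small, and the second that neighboring pores communicate. For example, they hold if each $Q\in\cQ_\sigma$ contains a solid ball and a fluid ball of radius $c\sigma$, and $\omega\cap3Q$ lies in a John subdomain of $\omega\cap MQ$ with a uniform constant \cite{ADM}. The solid may be connected. They also hold for the non-periodic media of Righi and Shen \cite{RS}, which have one hole of size $\e\eta$ in each cell of size $\e$. In that case $M$ is independent of $\e$ and $\eta$, and $\sigma\approx\sigma_\e$, where $\sigma_\e=\e\eta^{-1/2}$ for $d=3$ and $\sigma_\e=\e|\ln\eta|^{1/2}$ for $d=2$. See Lemma \ref{lemma-RS}.

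For a bounded Lipschitz domain $\Omega$, let $\Omega^t=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)>t\}$. We allow $\Omega_\sigma$ to be any open subset of $\Omega$ such that
\begin{equation}\label{Osigma}
\Omega_\sigma\cap\Omega^{M\sigma}=\omega\cap\Omega^{M\sigma}.
\end{equation}
Thus the obstacles near $\partial\Omega$ may be cut, removed or changed at will. Velocities are extended to the solid by zero. Let $\cK_\lambda$ be the set of measurable symmetric matrix fields with $\lambda I\le K\le\lambda^{-1}I$. Our main result is the following.

\begin{thm}\label{main-1}
Let $\omega$ be a porous medium at scale $\sigma$ with constant $M$, and let $h\ge\sigma$. There exists $K\in\cK_\lambda$, with $\lambda=\lambda(d,M)>0$, which is constant on each cube of $\cQ_h$ and has the following property. Let $\Omega$ be a bounded Lipschitz domain, let $\Omega_\sigma$ satisfy \eqref{Osigma}, and let $F\in H^1(\Omega;\R^d)$. Then the solutions of \eqref{Stokes} and \eqref{Darcy} satisfy
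\begin{equation}\label{rate}
\|u-U\|_{H^1(\Omega)^*}+\inf_{c\in\R}\|\pi-P-c\|_{L^2(\omega\cap\Omega^{C\sigma})}\le Ch^\beta\|F\|_{H^1(\Omega)},
\end{equation}
where $C$ and $\beta>0$ depend only on $d$, $M$ and $\Omega$.
\end{thm}

The permeability depends on neither $\Omega$ nor $F$. It need not be given by a cell formula. The exponent $\beta$ that we obtain is small, and we do not know its best value.

The next three theorems concern regularity at scales above $\sigma$. By dilation we may take $\sigma=1$. Let $Q_z=z+[0,1)^d$ and let $\pi_z$ be the average of $\pi$ over $\omega\cap Q_z$.

\begin{thm}\label{main-2}
Let $\omega$ be a porous medium at scale $1$. Suppose that $-\Delta u+\nabla\pi=0$ and $\dv u=g$ in $\omega\cap Q(x_0,R)$, and that $u=0$ on $\partial\omega\cap Q(x_0,R)$, where $R\ge C$. Let
$$\Theta=R^{1-\frac d2}\|u\|_{H^1(Q(x_0,R))}+R^{2-\frac d2}\|g\|_{L^2(Q(x_0,R))}.$$
Then, for $1\le r\le R$ and $z,z'\in\Z^d\cap Q(x_0,R/2)$,
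\begin{equation}\label{Holder}
r^{1-\frac d2}\|u\|_{H^1(Q(x_0,r))}\le C\Big(\frac rR\Big)^\gamma\Theta\qquad\text{and}\qquad|\pi_z-\pi_{z'}|\le C\Big(\frac{|z-z'|}{R}\Big)^\gamma\Theta,
\end{equation}
where $C$ and $\gamma>0$ depend only on $d$ and $M$.
\end{thm}

Let $\cA f(x)=\|f\|_{L^2(Q(x,1))}$, and let $K$ be the permeability constructed for $h=\sigma=1$. By Meyers' estimate \cite{Me}, there exist $q>2$ and $N_0$, depending only on $d$ and $M$, such that
\begin{equation}\label{RH}
\Big(\fint_Q|\cA\nabla P|^q\Big)^{1/q}\le N_0\Big(\fint_{4Q}|\nabla P|^2\Big)^{1/2}
\end{equation}
whenever $Q$ has side at least $1$ and $\dv K\nabla P=0$ in $4Q$.

\begin{thm}\label{main-3}
Let $\omega$ be a porous medium at scale $1$, and let $q>2$ be any exponent for which \eqref{RH} holds with some $N_0$. Let $2\le p<q$ and $F,f\in L^2\cap L^p$. If $u\in H^1_0(\omega;\R^d)$ solves $-\Delta u+\nabla\pi=F+\dv f$ and $\dv u=0$ in $\omega$, then
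\begin{equation}\label{CZ}
\|\cA u\|_{L^p(\R^d)}+\|\cA\nabla u\|_{L^p(\R^d)}\le C\big\{\|F\|_{L^p(\R^d)}+\|f\|_{L^p(\R^d)}\big\},
\end{equation}
where $C$ depends only on $d$, $M$, $p$, $q$ and $N_0$.
\end{thm}

For Laplace's equation the analogous estimate holds for all $2\le p<\infty$ \cite[Theorem 1.3]{RS}. This is not so for the Stokes equations: for every $p>2$, \eqref{CZ} fails in some medium of the type considered in \cite{RS}. See Theorem \ref{thm-counter}.

The Stokes equations have no maximum principle. Our last result shows that the cell averages of the pressure nevertheless obey Kirchhoff's law for a network with positive conductances, with no error term.

\begin{thm}\label{main-4}
Let $\omega$ be a porous medium at scale $1$. There is a symmetric matrix $(a_{zz'})_{z,z'\in\Z^d}$ with
\begin{equation}\label{weights}
ce^{-C|z-z'|}\le a_{zz'}\le Ce^{-c|z-z'|}\qquad\text{and}\qquad\sum_{z'}a_{zz'}=1
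\end{equation}
that has the following property. Suppose that $-\Delta u+\nabla\pi=F$ and $\dv u=g$ in $\omega$, that $u=0$ on $\partial\omega$, and that $\|u\|_{H^1(Q_z)}+\|F\|_{L^2(Q_z)}$ grows at most polynomially. Then
\begin{equation}\label{MV}
\Big|\pi_z-\sum_{z'}a_{zz'}\pi_{z'}\Big|\le C\sum_{z'}e^{-c|z-z'|}\big\{\|F\|_{L^2(Q_{z'})}+\|g\|_{L^2(Q_{z'})}\big\}.
\end{equation}
The constants depend only on $d$ and $M$. In particular, $\pi_z=\sum_{z'}a_{zz'}\pi_{z'}$ if $F=0$ and $g=0$.
\end{thm}

Network models of porous media go back to Fatt \cite{Fa}. Theorem \ref{main-4} says that an exact one always exists, provided that edges of all lengths with exponentially decaying weights are admitted.

Darcy's law for periodic media was proved by Tartar \cite{T} and extended by Allaire \cite{A1,A2} to connected solids and to small holes. A rate was obtained in \cite{MM}. The sharp rate $\sqrt\sigma$ is proved in \cite{S-rate} and, under weaker regularity assumptions, in \cite{L}, where a local inf-sup condition close to (H2) is used. For rates with small holes see \cite{JLP}. Non-periodic results are known for stationary random media \cite{BK,Gi}, for local perturbations of a periodic medium \cite{W}, and for piecewise periodic media \cite{S-mult}. In each case the structure of the medium supplies the permeability. Multiscale methods such as \cite{CHP} need no structure, but they produce a finite element space rather than a law of the form \eqref{Darcy}. For scalar equations, Gallistl and Peterseim \cite{GP} construct a nonlocal effective kernel, and justify a local piecewise constant tensor under an a posteriori criterion. To our knowledge, no rate for Darcy's law was previously known under (H1)--(H2) alone.

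Uniform estimates in perforated domains were first considered by Masmoudi \cite{Ma}. For the Stokes equations in periodic media, large-scale regularity and $W^{k,p}$ estimates are due to Shen \cite{S-reg}. The extension of the small-hole theory to the Stokes equations is proposed in \cite{S-unif}. Our starting point is \cite{RS}, where periodicity is removed for Laplace's equation by comparison with an intermediate Schr\"odinger equation whose potential is read off from the individual holes. For the Stokes equations the intermediate equation is Darcy's law, and the main difficulty is to find its coefficient.

We measure the quality of a permeability by the defect in a reciprocity relation. Let $\sigma=1$ and $\|\cdot\|=\|\cdot\|_{L^2}$. Let $V=H^1_0(\omega;\R^d)$ and $X=\{\xi\in L^2(\R^d;\R^d):\curl\xi\in L^2\}$. A \emph{Stokes field} is a triple $s=(u,\rho,\xi)\in V\times L^2(\omega)\times X$ whose residual $r=-\Delta u+\nabla\rho-\xi$ belongs to $L^2(\omega)$. A \emph{Darcy field} is a $G\in X$ with $\dv KG\in L^2$. For $\ell\ge1$ put
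$$
\aligned
N_\ell(s)&=\|u\|_{H^1}+\|\rho\|+\|\xi\|+\ell\big(\|\dv u\|+\|\curl\xi\|+\|r\|\big),\\
N_\ell(G)&=\|G\|+\ell\big(\|\curl G\|+\|\dv KG\|\big).
\endaligned
$$
Let $\cW(K,\ell)$ be the smallest constant such that, for all $s$ and $G$,
\begin{equation}\label{W}
\Big|\int_{\R^d}(u-K\xi)\cdot G\Big|\le\cW(K,\ell)\,N_\ell(s)\,N_\ell(G).
\end{equation}

\begin{thm}\label{thm-W}
Let $\omega$ be a porous medium at scale $1$ and let $h\ge1$. There exists $K\in\cK_\lambda$, constant on each cube of $\cQ_h$, such that $\cW(K,\ell)\le C(h/\ell)^\alpha$ for all $\ell\ge h$. The constants $\lambda$, $C$ and $\alpha\in(0,1/2]$ depend only on $d$ and $M$.
\end{thm}

This is the permeability used in all the theorems above. To construct it, we first apply the compactness method of Murat and Tartar \cite{MT}, which gives a small defect at one large scale but no rate. Suppose now that the defect at scale $\ell$ is $\kappa$. We represent it by an almost local symmetric form. At a suitable intermediate scale, every Darcy field is close to a combination of $d$ correctors on each cube, so the form reduces to one symmetric matrix of size $O(\kappa)$ per cube. The key observation is that each such matrix can be cancelled by changing $K$ by $O(\kappa)$ on the cube. This step uses the $2\times2$ minors of the correctors and is the main reason for the restriction $d\le3$. The new defect is at most $\kappa/2$ at the scale $\Lambda\ell$, with $\Lambda$ fixed, and iteration gives a power rate. The passage from approximation to regularity follows the scheme of \cite{AL,AS} and the real-variable method of \cite{S05,S07}.

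The paper is arranged as follows. Section \ref{sec-R} derives Theorem \ref{main-1} from Theorem \ref{thm-W}, which is proved in Sections \ref{sec-I}--\ref{sec-rate}. Theorems \ref{main-2} and \ref{main-3} are proved in Section \ref{sec-L}, and Theorem \ref{main-4} in Section \ref{sec-MV}. Section \ref{sec-ex} treats the media of \cite{RS} and contains the counterexample.

\section{Reduction to the reciprocity estimate}\label{sec-R}

Unless stated otherwise, $\sigma=1$ and constants depend only on $d$ and $M$. We write $\|\cdot\|_D$ for the norm of $L^2(D)$, and $N_{\ell,D}$ for $N_\ell$ with all norms taken over $D$. Let $\Pi_t$ denote averaging on the cubes of $\cQ_t$, and let $\Pi=\Pi_1$.

As in \cite{LA}, a pressure $\pi$ is extended to $Q_z\setminus\omega$ by the value $\pi_z$. Let $\cP$ be the closed subspace of $L^2(\R^d)$ formed by these extensions. The extension is bounded from $L^2(\omega)$ to $\cP$, and $\Pi\pi=\pi_z$ on $Q_z$. Fix $\vartheta\in C_0^\infty(2Q_0)$ with $\sum_z\vartheta(\cdot-z)=1$, and define
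$$\bar\pi=\sum_z\pi_z\,\vartheta(\cdot-z).$$

\begin{lemma}\label{lemma-P}
If $-\Delta u+\nabla\pi=F$ in $\omega\cap MQ_z$, then
$$\|\pi-\pi_z\|_{Q_z}+\|\pi-\bar\pi\|_{Q_z}+\|\nabla\bar\pi\|_{Q_z}\le C\big\{\|\nabla u\|_{MQ_z}+\|F\|_{MQ_z}\big\}.$$
\end{lemma}

\begin{proof}
Let $c$ be the mean of $\pi$ on $\omega\cap3Q_z$. Test the equation with the field given by (H2) for $g=\pi-c$. This bounds $\|\pi-c\|_{\omega\cap3Q_z}$, and hence $|\pi_{z'}-c|$ for $|z'-z|_\infty\le1$, by the right-hand side.
\end{proof}

Velocities are weak solutions in $\{v\in H^1_0:\dv v=0\}$ when the flow is incompressible. The argument above, applied to smooth $g$, then also shows that the pressure is square integrable up to the pore walls wherever (H2) is available.

Fields can be localized. Let $\ell\ge1$ and $\chi\in C_0^\infty(D)$ with $|\chi|\le1$ and $|\nabla\chi|+|\nabla^2\chi|\le C/\ell$. The residual of $\chi s=(\chi u,\chi\rho,\chi\xi)$ is $\chi r-2(\nabla\chi\cdot\nabla)u-u\Delta\chi+\rho\nabla\chi$. Therefore
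\begin{equation}\label{cut}
N_\ell(\chi s)\le CN_{\ell,D}(s)\qquad\text{and}\qquad N_\ell(\chi G)\le CN_{\ell,D}(G),
\end{equation}
even if $s$ and $G$ are defined only in $D$.

\begin{proof}[Proof of Theorem \ref{main-1}]
Here $\sigma$ is arbitrary, constants may depend on $\Omega$, and $K$ is given by Theorem \ref{thm-W} after a dilation. Poincar\'e's inequality in a strip along $\partial\Omega$, together with (H1) applied after a cutoff, gives $\|v\|\le C\sigma\|\nabla v\|$ on $H^1_0(\Omega_\sigma)$. Hence $\|u\|+\sigma\|\nabla u\|\le C\|F\|$.

If $C_1$ is large, $\Omega^{C_1\sigma}$ is empty unless $\sigma$ is small. For small $\sigma$ there is a domain $\Omega'$ with $\Omega^{C_1\sigma}\subset\Omega'\subset\Omega^{4dM\sigma}$ whose Lipschitz character is independent of $\sigma$. By Lemma \ref{lemma-P},
\begin{equation}\label{R-1}
\|\nabla\bar\pi\|_{\Omega'}+\sigma^{-1}\|\pi-\bar\pi\|_{\Omega'}\le C\|F\|.
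\end{equation}
Extend $\bar\pi|_{\Omega'}$ to $\Omega$ with $\|\nabla\bar\pi\|_\Omega\le C\|F\|$, and put $\xi=F-\nabla\bar\pi$. These bounds give \eqref{rate} unless $h$ is small, which we now assume.

Normalize $\|F\|_{H^1}=1$. Let $\|F'\|_{H^1(\Omega)}+\|g'\|_\Omega\le1$ with $\int_\Omega g'=0$. Let $G=F'-\nabla P'$ solve $\dv KG=g'$ in $\Omega$ and $KG\cdot n=0$ on $\partial\Omega$. Since $u$ and $U$ are orthogonal to gradients,
\begin{equation}\label{R-2}
\int_\Omega(u-K\xi)\cdot G=\int_\Omega(u-U)\cdot F'-\int_\Omega(\bar\pi-P)g'.
\end{equation}
Meyers' estimate for the Neumann problem \cite{Gr} gives $\|G\|_{L^q(\Omega)}\le C$ for some $q>2$. Let $t=\sqrt h$. Choose cutoffs at scale $t$ such that $\zeta=1$ on $\Omega^{3t}$, $\operatorname{supp}\zeta\subset\Omega^{2t}$, $\chi=1$ on $\Omega^{2t}$ and $\operatorname{supp}\chi\subset\Omega^t$. After dilating by $1/\sigma$, we apply Theorem \ref{thm-W} with $\ell=t/\sigma$ to the fields $\chi(u,\pi-\bar\pi,\xi)$ and $\zeta G$. By \eqref{cut} and \eqref{R-1},
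$$\Big|\int_\Omega(u-K\xi)\cdot G\Big|\le C(h/t)^\alpha+C\|(1-\zeta)G\|_\Omega\le Ch^{\alpha/2}+Ct^{\frac12-\frac1q}.$$
Now \eqref{rate} follows from \eqref{R-2} and \eqref{R-1}.
\end{proof}

\section{An intermediate problem}\label{sec-I}

In this section $K\in\cK_\lambda$, $\ell\ge1$, and constants may also depend on $\lambda$. Given data $y=(F,g)\in L^2(\R^d;\R^d)\times L^2(\R^d)$, let $(u,\pi)\in V\times\cP$ solve
\begin{equation}\label{IS}
-\Delta u+\nabla\pi=F\quad\text{in }\omega,\qquad\int\rho\,(\dv u+\ell^{-2}\pi-g)=0\quad\text{for all }\rho\in\cP.
\end{equation}
Let $P\in H^1(\R^d)$ solve
\begin{equation}\label{ID}
G=F-\nabla P,\qquad\dv KG+\ell^{-2}P=g.
\end{equation}
Both problems are well posed by the Lax--Milgram theorem. The energy estimates, Lemma \ref{lemma-P}, and the choice $\rho=\dv u$ on $\omega$ give
\begin{equation}\label{energy}
\aligned
\|u\|_{H^1}+\|\pi-\bar\pi\|+\|\nabla\bar\pi\|+\ell^{-1}\|\pi\|+\ell\|\dv u\|&\le C(\|F\|+\ell\|g\|),\\
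\|G\|+\|\nabla P\|+\ell^{-1}\|P\|+\ell\|\dv KG\|&\le C(\|F\|+\ell\|g\|).
\endaligned
\end{equation}
We use primes for a second set of data and its solutions. Define
$$S_\ell(y,y')=\int u\cdot F'-\pi g',\qquad D^K_\ell(y,y')=\int KG\cdot F'-Pg',\qquad E^K_\ell=S_\ell-D^K_\ell.$$
These forms are symmetric. Indeed, testing the equations shows that
$$S_\ell(y,y')=\int\nabla u:\nabla u'+\ell^{-2}\pi\pi'-\pi'g-\pi g',$$
and the same holds for $D_\ell^K$ with $KG\cdot G'$ in place of $\nabla u:\nabla u'$ and $P$ in place of $\pi$. Similarly, if $B$ is symmetric, $K+B\in\cK_\lambda$, and $\widetilde G$ solves \eqref{ID} for $K+B$, then $D_\ell^{K+B}(y,y')-D^K_\ell(y,y')=\int B\widetilde G\cdot G'$. We also have $\|\widetilde G-G\|\le C\|B\|_\infty\|G\|$. Thus
\begin{equation}\label{pert}
\Big|E_\ell^{K+B}(y,y')-E^K_\ell(y,y')+\int BG\cdot G'\Big|\le C\|B\|_\infty^2\|G\|\|G'\|.
\end{equation}

For $F\in X$ put $|y|_\ell=\|F\|+\ell\|\curl F\|+\ell\|g\|$, and let
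$$\cE(K,\ell)=\sup\big\{|E^K_\ell(y,y')|:\ |y|_\ell\le1,\ |y'|_\ell\le1\big\}.$$
We identify $F$ with $(F,0)$. Taking $F'=0$ shows that
\begin{equation}\label{pi-P}
\|\pi-P\|\le\ell\,\cE(K,\ell)\,|y|_\ell.
\end{equation}

Suppose that $u\in V$, $\rho\in\cP$, $\xi\in L^2$ and $-\Delta u+\nabla\rho=\xi$ in $\omega$. Then $(u,\rho)$ solves \eqref{IS} with data $(\xi,\dv u+\ell^{-2}\rho)$. If $G$ is any Darcy field, the solution of \eqref{ID} with data $(G,\dv KG)$ is $P=0$. Hence
\begin{equation}\label{ident}
E^K_\ell\big((\xi,\dv u+\ell^{-2}\rho),(G,\dv KG)\big)=\int(u-K\xi)\cdot G-\int\rho\,\dv KG.
\end{equation}

\begin{lemma}\label{lemma-EW}
Let $|y|_\ell,|y'|_\ell\le1$ and $\xi=F-\nabla\bar\pi$. Then
\begin{equation}\label{E-W}
E^K_\ell(y,y')=\int(u-K\xi)\cdot G'+O(\ell^{-1}).
\end{equation}
Moreover, $\cE(K,\ell)\le C\cW(K,\ell)+C\ell^{-1}$ and $\cW(K,\ell)\le C\cE(K,\ell)+C\ell^{-1}$.
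\end{lemma}

\begin{proof}
Integration by parts gives
$$\int(u-K\xi)\cdot G'=\int u\cdot F'+\int P'\dv u-\int KG'\cdot F-\int\bar\pi\,(g'-\ell^{-2}P').$$
Taking $\rho=\Pi P'$ in \eqref{IS} and using \eqref{energy}, we get $\int P'\dv u=\int P'(g-\ell^{-2}\pi)+O(\ell^{-1})$. Replacing $\bar\pi$ by $\pi$ in the last integral also costs $O(\ell^{-1})$. What remains is $S_\ell(y,y')-D_\ell^K(y',y)$, which proves \eqref{E-W}. Since $s=(u,\pi-\bar\pi,\xi)$ is a Stokes field and $N_\ell(s)+N_\ell(G')\le C$, the bound for $\cE$ follows.

Conversely, let $s=(u,\rho,\xi)$ and $G$ be any fields with $N_\ell\le1$. Apply \eqref{ident} with $\xi+r$ in place of $\xi$. By \eqref{energy}, the terms containing $r$ or $\rho$ are $O(\ell^{-1})$. Hence $\int(u-K\xi)\cdot G=E_\ell^K\big((\xi,\dv u),(G,\dv KG)\big)+O(\ell^{-1})$, which gives the bound for $\cW$.
\end{proof}

The next lemma says that $E_\ell^K$ is almost local, with an error proportional to its own size.

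\begin{lemma}\label{lemma-com}
Let $|F|_\ell,|F'|_\ell\le1$, $|\psi|\le1$ and $|\nabla\psi|\le\theta/\ell$, where $\theta\le1$. Then
$$|E^K_\ell(\psi F,F')-E^K_\ell(F,\psi F')|\le C\theta\,\cE(K,\ell)+C\ell^{-1}.$$
\end{lemma}

\begin{proof}
Test the equation for $u$ with $\psi u'$, and the second equation for $u'$ with $(\Pi\psi)\pi\in\cP$. Since $|\psi-\Pi\psi|\le C/\ell$, we obtain from \eqref{energy} that
$$S_\ell(\psi F,F')=\int\psi F\cdot u'=\int\psi\,(\nabla u:\nabla u'+\ell^{-2}\pi\pi')-\int\pi\,\nabla\psi\cdot u'+O(\ell^{-1}).$$
In the same way,
$$D^K_\ell(\psi F,F')=\int\psi\,(KG\cdot G'+\ell^{-2}PP')-\int P\,\nabla\psi\cdot KG'.$$
Thus, up to $O(\ell^{-1})$, the difference to be estimated is
$$\int\nabla\psi\cdot(\pi'u-P'KG)=\int(\pi'-P')\nabla\psi\cdot u+E^K_\ell(F,P'\nabla\psi)$$
minus the same expression with primed and unprimed quantities exchanged. The first term on the right is at most $C\theta\,\cE(K,\ell)$ by \eqref{pi-P}. So is the second, because $\curl(P'\nabla\psi)=\nabla P'\wedge\nabla\psi$ gives $|P'\nabla\psi|_\ell\le C\theta$.
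\end{proof}

\section{A first approximation of the permeability}\label{sec-first}

Let $S$ be a cube of side $t$. By \cite{CM}, a field $G\in L^2(S)$ with $\curl G\in L^2(S)$ has a decomposition, linear in $G$,
\begin{equation}\label{Hodge}
G=\nabla\phi+b,\qquad\|b\|_S+t\|\nabla b\|_S\le Ct\|\curl G\|_S,\qquad\int_S\phi=0.
\end{equation}

\begin{lemma}\label{lemma-M}
Let $Q$ be a cube of side $t$, let $K\in\cK_\lambda$, and let $\mathcal B$ be the set of Darcy fields on $3Q$ with $N_{t,3Q}(G)\le1$. There are $C$ and $\nu\in(0,1/2)$, depending only on $d$ and $\lambda$, such that
\begin{equation}\label{layer}
\|G\|_D\le C(|D|/|Q|)^\nu\qquad\text{for all }G\in\mathcal B\text{ and }D\subset Q.
\end{equation}
For each $\delta>0$, the set $\mathcal B$ contains a $\delta$-net for the norm of $L^2(Q)$ with at most $n(d,\lambda,\delta)$ elements.
\end{lemma}

\begin{proof}
We may take $t=1$. Use \eqref{Hodge} on $3Q$ and put $g=\dv KG$, so that $\dv K\nabla\phi=g-\dv Kb$. Since $H^1\subset L^6$ and $L^2\subset W^{-1,6}$, Meyers' estimate bounds $G$ in $L^q(Q)$ for some $q>2$. This gives \eqref{layer}. Caccioppoli's inequality gives
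$$\|G\|_Q\le C\big\{\|\phi\|_{3Q}+\|b\|_{3Q}+\|g\|_{H^{-1}(3Q)}\big\}.$$
For $G\in\mathcal B$, the triple $(\phi,b,g)$ lies in a compact subset of $L^2\times L^2\times H^{-1}$ that does not depend on $K$. The second assertion follows.
\end{proof}

Consider media $\omega_n$ with the same constant $M$, and cubes $Q^n$ of side $\ell_n\to\infty$. Call a sequence of Stokes fields $s_n$ \emph{bounded} if $N_{\ell_n,Q^n}(s_n)\le C|Q^n|^{1/2}$. Transplant the fields to the unit cube $Y$ by translation and dilation, and put $t_n=1/\ell_n$. Then
\begin{equation}\label{scaled}
-t_n^2\Delta u_n+t_n\nabla\rho_n=\xi_n+r_n,
\end{equation}
and $u_n$, $t_n\nabla u_n$, $\rho_n$, $\xi_n$, $\dv u_n$, $\curl\xi_n$ and $r_n/t_n$ are bounded in $L^2(Y)$. By a \emph{limit} we mean a weak limit $(u,\xi)$ of $(u_n,\xi_n)$ in $L^2(Y)$.

\begin{lemma}\label{lemma-H}
If $(u,\xi)$ and $(u',\xi')$ are limits along the same subsequence, then
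\begin{equation}\label{recip}
u\cdot\xi'=u'\cdot\xi\quad\text{a.e.}
\end{equation}
Moreover, there are a subsequence and $K\in\cK_{2\lambda}$, with $\lambda=\lambda(d,M)>0$, such that $u=K\xi$ for every limit along any further subsequence.
\end{lemma}

\begin{proof}
Let $\zeta\in C_0^\infty(Y)$. Test \eqref{scaled} with $\zeta u_n'$ and use the div-curl lemma \cite{MT}. We obtain
\begin{equation}\label{en-conv}
t_n^2\int\zeta\,\nabla u_n:\nabla u_n'\longrightarrow\int\zeta\,\xi\cdot u'.
\end{equation}
This proves \eqref{recip}. Applying (H1) to $\zeta u_n$ and using \eqref{en-conv} with $\zeta^2$, we also get $|u|^2\le M^2\,u\cdot\xi$ a.e.

For $a\in\R^d$ and $k\ge1$, solve \eqref{IS} in $\omega_n$ with $\ell=\ell_n/k$ and data $(\chi_na,0)$. Here $\chi_n$ is a cutoff at scale $\ell_n$, equal to $1$ on $2Q^n$ and supported in $3Q^n$. By \eqref{energy}, for each $k$ the fields $(u_n,\pi_n-\bar\pi_n,\chi_na-\nabla\bar\pi_n)$ form a bounded sequence. Along a diagonal subsequence they have limits $(u^{a,k},\xi^{a,k})$ that are linear in $a$ and bounded in $L^2(Y)$ uniformly in $k$. Furthermore, $\xi^{a,k}=a-\nabla P^{a,k}$ with $\|P^{a,k}\|_Y\le C|a|/k$. Thus, along a subsequence of $k$,
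$$\xi^{a,k}\rightharpoonup a\qquad\text{and}\qquad u^{a,k}\rightharpoonup Ka\qquad\text{in }L^2(Y)$$
for some matrix field $K\in L^2(Y)$. Let $(u,\xi)$ be any limit. Letting $k\to\infty$ in $u\cdot\xi^{a,k}=u^{a,k}\cdot\xi$ gives $u=K^T\xi$. In particular $u^{a,k}=K^T\xi^{a,k}$, and letting $k\to\infty$ again gives $K=K^T$.

It remains to prove ellipticity. Fix $a$ and take a finite convex combination over $k$ of the sequences above, with limit $(K\xi,\xi)$. In $\omega_n\cap2Q^n$ it solves $-\Delta u_n+\nabla(\pi_n-a\cdot x)=0$, and
$$\xi_n=-\nabla\,\overline{(\pi_n-a\cdot x)}+\nabla(a\cdot x-\overline{a\cdot x}).$$
The function $a\cdot x-\overline{a\cdot x}$ and its gradient are uniformly bounded. So the last term tends weakly to zero after transplanting. The first term is controlled on each cell by Lemma \ref{lemma-P}. With \eqref{en-conv} this gives
$$\int\zeta^2|\xi|^2\le C\liminf_{n\to\infty}t_n^2\int\zeta^2|\nabla u_n|^2=C\int\zeta^2K\xi\cdot\xi.$$
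Hence $|\xi|^2+|K\xi|^2\le CK\xi\cdot\xi$ a.e. By Mazur's lemma, a sequence of such combinations $\xi$ converges to $a$ a.e. Therefore $|a|^2+|Ka|^2\le CKa\cdot a$ a.e.
\end{proof}

From now on $\lambda$ is the constant in Lemma \ref{lemma-H}.

\begin{thm}\label{thm-first}
Let $\kappa>0$, and let $\Lambda_0$ be a power of $2$ that is sufficiently large in terms of $d$, $M$ and $\kappa$. For every $h_0\ge1$ there is $K_0\in\cK_{2\lambda}$, constant on the cubes of $\cQ_{h_0}$, such that $\cE(K_0,\Lambda_0h_0)\le\kappa$.
\end{thm}

\begin{proof}
Let $\ell=\Lambda_0h_0$. By Lemma \ref{lemma-EW} it is enough to make $\cW(K_0,\ell)$ small. Fix $\zeta\in C_0^\infty(Y)$ with $0\le\zeta\le1$ and $|\{\zeta\ne1\}\cap Y|\le\tau$. Let $\zeta_Q$ be its transplant to $Q\in\cQ_\ell$. We claim that, if $\Lambda_0$ is large, we can choose $K_0$ on each $Q$ so that
\begin{equation}\label{claim}
\Big|\int\zeta_Q(u-K_0\xi)\cdot G\Big|\le\tau N_{\ell,Q}(s)N_{\ell,Q}(G)
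\end{equation}
for all Stokes fields $s$ and all Darcy fields $G$ on $Q$. Summing over $Q$ and using \eqref{layer} then gives $\cW(K_0,\ell)\le C\tau^\nu$, which proves the theorem.

Suppose that the claim fails for a sequence of media, meshes and cubes with $\Lambda_0=\Lambda_n\to\infty$. Let $K$ be given by Lemma \ref{lemma-H}, and let $K_n=\Pi_{1/\Lambda_n}K$. This is an admissible choice of $K_0$ after transplanting, and $K_n\to K$ a.e. So there are normalized fields $s_n$ and $G_n$ with $|\int_Y\zeta(u_n-K_n\xi_n)\cdot G_n|>\tau$. Along a subsequence, $(u_n,\xi_n)\rightharpoonup(K\xi,\xi)$ and $G_n\rightharpoonup G$, and hence $K_nG_n\rightharpoonup KG$. The div-curl lemma applies to both $u_n\cdot G_n$ and $\xi_n\cdot K_nG_n$. It shows that the integral tends to zero, which is a contradiction.
\end{proof}

\section{Correctors}\label{sec-C}

Let $K\in\cK_\lambda$ and let $S$ be a cube of side $t$. For $a\in\R^d$, let $w_S^a$ solve
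$$\dv K\nabla w^a_S=0\quad\text{in }S,\qquad w^a_S=a\cdot x\quad\text{on }\partial S.$$
Then $\fint_S|\nabla w^a_S|^2\le\lambda^{-2}|a|^2$. Given $\tau\in(0,1/4)$, let $\zeta_S$ be a cutoff with $0\le\zeta_S\le1$ and $|\nabla\zeta_S|\le C/(\tau t)$. We take it equal to $0$ within distance $\tau t/2$ of $\partial S$, and equal to $1$ at distance more than $\tau t$. For a partition into cubes $S$, define
\begin{equation}\label{sharp}
G^\flat=\sum_S1_S\nabla w_S^{a_S},\qquad G^\sharp=\sum_S\zeta_S\nabla w_S^{a_S},\qquad\text{where }a_S=\fint_SG.
\end{equation}

\begin{lemma}\label{lemma-flat}
For each $\delta\in(0,1)$ there are $\tau$ and $k_0$, depending only on $d$, $\lambda$ and $\delta$, with the following property. For every $K\in\cK_\lambda$ and every cube $Q$ of side $L$, there is $k\le k_0$ such that the partition of $Q$ into $2^{kd}$ equal cubes satisfies
$$\|G-G^\flat\|_Q+\|G-G^\sharp\|_Q\le\delta N_{L,3Q}(G)\qquad\text{for all Darcy fields }G.$$
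\end{lemma}

\begin{proof}
We may assume that $Q=[0,1)^d$. Fix an integer $j\ge1$, and let $G_1,\dots,G_n$ be a $2^{-j}$-net as in Lemma \ref{lemma-M}. Write $\Pi^k=\Pi_{2^{-k}}$. Martingale increments are orthogonal in $L^2(Q)$. Hence there is $k\in\{j,2j,\dots,n4^jj\}$ such that
\begin{equation}\label{pigeon}
\|\Pi^{k+j}G_i-\Pi^kG_i\|_Q\le2^{-j}\qquad\text{for all }i.
\end{equation}

Let $G$ be one of the $G_i$, and let $S$ be a cube of the partition, of side $t=2^{-k}$. Write $a=a_S$, $w=w_S^a$, $\zeta=\zeta_S$, and $G=\nabla\phi+b$ as in \eqref{Hodge}. Let $\varphi$ be $\phi-a\cdot x$ minus its mean on $S$. Choose $v\in H^1_0(S;\R^d)$ with $\dv v=\varphi$ and $\|\nabla v\|\le C\|\varphi\|_S$. Then
$$\|\varphi\|_S^2=-\int_S(\Pi^{k+j}G-a)\cdot v-\int_SG\cdot(v-\Pi^{k+j}v)+\int_Sb\cdot v,$$
and so
\begin{equation}\label{varphi}
t^{-1}\|\varphi\|_S\le C\big\{\|\Pi^{k+j}G-a\|_S+2^{-j}\|G\|_S+\|b\|_S\big\}.
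\end{equation}
The function $\psi=\zeta\varphi-(w-a\cdot x)$ belongs to $H^1_0(S)$, and
$$\nabla\psi=G-\nabla w+H,\qquad\text{where }H=-(1-\zeta)(G-a)-\zeta b+\varphi\nabla\zeta.$$
Since $\int_SK(G-\nabla w)\cdot\nabla\psi=-\int_S\psi\dv KG$, it follows that
$$\|G-\nabla w\|_S\le C\|H\|_S+Ct\|\dv KG\|_S.$$
We square, sum over $S$, and use \eqref{layer}, \eqref{Hodge}, \eqref{pigeon}, \eqref{varphi} and $t\le2^{-j}$. The result is
$$\|G-G^\flat\|_Q\le C(\tau^\nu+\tau^{-1}2^{-j}).$$
The map $G\mapsto G^\flat$ is linear and bounded on $L^2(Q)$. So this estimate extends from the net to all $G$ with $N_{1,3Q}(G)\le1$. By \eqref{layer} again, $\|G^\flat-G^\sharp\|_Q\le C\tau^\nu+\|G-G^\flat\|_Q$. It remains to choose first $\tau$ small and then $j$ large.
\end{proof}

For a symmetric matrix $T$, let $Z_T=\sum_{i,j}T_{ij}\nabla w_S^{e_i}\otimes\nabla w_S^{e_j}$. We use the Frobenius norm for matrices.

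\begin{lemma}\label{lemma-ND}
There is $c=c(\lambda)>0$ such that $\fint_S|Z_T|\ge c|T|$.
\end{lemma}

\begin{proof}
Write $T=\sum_it_i\,a_i\otimes a_i$ with $\{a_i\}$ orthonormal, and let $b_i=\nabla w_S^{a_i}$. Then $Z_T=\sum_it_i\,b_i\otimes b_i$. Since $d\le3$, after changing the sign of $T$ and relabeling, we may assume that $t_i\ge0$ for $i<d$. If $n$ is a unit vector orthogonal to $b_d(x)$, then $Z_T(x)n\cdot n\ge t_i(b_i(x)\cdot n)^2$ for $i<d$. Hence
$$t_i\,|b_i\wedge b_d|^2\le|Z_T|\,|b_d|^2.$$
The $2\times2$ minors are null Lagrangians on $H^1$, so $\fint_Sb_i\wedge b_d=a_i\wedge a_d$. By the Cauchy inequality,
$$t_i^{1/2}\le t_i^{1/2}\fint_S|b_i\wedge b_d|\le\lambda^{-1}\Big(\fint_S|Z_T|\Big)^{1/2}\qquad\text{for }i<d.$$
Finally, $1\le\fint_S|b_i|^2\le\lambda^{-2}$ for all $i$. Taking the trace gives $|t_d|\le\sqrt d\fint_S|Z_T|+\lambda^{-2}\sum_{i<d}t_i$.
\end{proof}

\begin{lemma}\label{lemma-B}
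There exist $\delta_0\in(0,\lambda/2)$ and a power $J$ of $2$, depending only on $d$ and $\lambda$, with the following property. Suppose that $K_0\in\cK_{2\lambda}$ is constant on the cubes of $\cQ_{Jh}$, that $K$ is symmetric with $\|K-K_0\|_\infty\le\delta_0$, and that the cube $S$ is a union of cubes of $\cQ_{Jh}$. Then for each symmetric matrix $T'$ there is a symmetric field $B$ on $S$, constant on the cubes of $\cQ_h$, such that $\|B\|_\infty\le C|T'|$ and
$$\fint_SB\nabla w^a_S\cdot\nabla w_S^{a'}=T'a\cdot a'\qquad\text{for all }a,a'\in\R^d.$$
\end{lemma}

\begin{proof}
Let $|a|=1$ and $b=\nabla w_S^a$. Let $b^0$ be the corresponding gradient for $K_0$, so that $\fint_S|b-b^0|^2\le C\delta_0^2$. Meyers' estimate for the Dirichlet problem gives $\fint_S|b^0|^q\le C$ for some $q>2$. Thus the layers of width $\sqrt Jh$ along the faces of $\cQ_{Jh}$ contribute at most $CJ^{-c}$ to $\fint_S|b^0|^2$. Outside these layers, interior estimates for constant coefficients bound the $L^2$ norm of $\nabla b^0$ by $C(\sqrt Jh)^{-1}\|b^0\|_S$. Therefore
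$$\Big(\fint_S|b-\Pi_hb|^2\Big)^{1/2}\le C(\delta_0+J^{-c}).$$
It follows that $\fint_S|Z_T-\Pi_hZ_T|\le C(\delta_0+J^{-c})|T|$. By Lemma \ref{lemma-ND} we may fix $\delta_0$ and $J$ so that $\fint_S|\Pi_hZ_T|\ge c|T|$ for all $T$.

Now let $B$ range over the symmetric fields that are constant on the cubes of $\cQ_h$ and satisfy $\|B\|_\infty\le1$. The matrices $\big(\fint_SB\nabla w_S^{e_i}\cdot\nabla w_S^{e_j}\big)_{ij}$ form a compact convex set of symmetric matrices. Its support function is $T\mapsto\fint_S|\Pi_hZ_T|$. Hence it contains the ball of radius $c$ about the origin.
\end{proof}

\section{Convergence rates}\label{sec-rate}

\begin{thm}\label{thm-step}
There exist $\kappa_0>0$, $C_0$, and a power $\Lambda\ge4$ of $2$, depending only on $d$ and $M$, with the following property. Let $K_0$ and $K$ be as in Lemma \ref{lemma-B}, and let $\ell=2^jJh$ with $j\ge0$ an integer. Suppose that
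$$\cE(K,\ell)\le\kappa\le\kappa_0\qquad\text{and}\qquad\ell^{-1}\le\kappa^2.$$
Then there is a symmetric field $B$, constant on the cubes of $\cQ_h$, such that
$$\|B\|_\infty\le C_0\kappa\qquad\text{and}\qquad\cE(K+B,\Lambda\ell)\le\kappa/2.$$
\end{thm}

\begin{proof}
Let $\delta>0$ be small, and let $\tau$ and $k_0$ be given by Lemma \ref{lemma-flat}. Choose $\Lambda\ge2^{k_0}/(\tau\delta)$ and put $L=\Lambda\ell$. The constants below do not depend on $\delta$ or $\Lambda$. We write $E=E^K_\ell$.

\medskip
\noindent\textbf{Step 1: Choice of $B$.} Apply Lemma \ref{lemma-flat} to each $Q\in\cQ_L$. This gives a partition of $\R^d$ into cubes $S$ of side at least $\ell/(\tau\delta)$. Each $S$ is a union of cubes of $\cQ_{Jh}$, and $|\nabla\zeta_S|\le C\delta/\ell$. Hence $|\zeta_S\nabla w_S^a|_\ell\le C|a||S|^{1/2}$. Since $E$ is symmetric, Lemma \ref{lemma-B} gives a field $B$ with $\|B\|_\infty\le C_0\kappa$ and
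\begin{equation}\label{match}
\int_SB\nabla w_S^a\cdot\nabla w_S^{a'}=E(\zeta_S\nabla w_S^a,\zeta_S\nabla w^{a'}_S)\qquad\text{for all }S,a,a'.
\end{equation}
For $\kappa_0$ small we have $K+B\in\cK_\lambda$.

\medskip
\noindent\textbf{Step 2: The field $B$ represents $E$.} We claim that if $N_L(G)+N_L(G')\le C$, then
\begin{equation}\label{step2}
E(G,G')=\int BG\cdot G'+O(\delta\kappa+\kappa^2).
\end{equation}
By Lemma \ref{lemma-flat}, $\|G-G^\flat\|+\|G-G^\sharp\|\le C\delta$. Also $\ell\|\curl G^\sharp\|\le C\delta$ and $\ell\|\curl G\|\le C/\Lambda\le C\delta$. Thus $|G-G^\sharp|_\ell\le C\delta$, and
$$E(G,G')=E(G^\sharp,G'^\sharp)+O(\delta\kappa).$$
Choose cutoffs $\tilde\zeta_S$ supported in $S$, equal to $1$ near the support of $\zeta_S$, with $|\nabla\tilde\zeta_S|\le C\delta/\ell$. Let $\psi=\sum_S\pm\tilde\zeta_S$ with independent random signs. Since $\psi^2G'^\sharp=G'^\sharp$, Lemma \ref{lemma-com} gives
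$$E(\psi G^\sharp,\psi G'^\sharp)=E(G^\sharp,G'^\sharp)+O(\delta\kappa+\kappa^2).$$
Taking the expectation removes the terms that involve two different cubes. (One first truncates the sums \eqref{sharp}, which converge in $X$.) By \eqref{match}, the remaining terms add up to $\int BG^\flat\cdot G'^\flat$, which equals $\int BG\cdot G'+O(\delta\kappa)$. This proves \eqref{step2}.

\medskip
\noindent\textbf{Step 3: Change of scale.} Let $|y|_L,|y'|_L\le1$. Let $(u,\pi)$, $(G,P)$ and $(G',P')$ be the corresponding solutions of \eqref{IS} and \eqref{ID}, with $L$ in place of $\ell$. We claim that
\begin{equation}\label{step3}
E^K_L(y,y')=E(G,G')+O(\kappa/\Lambda+\Lambda\kappa^2).
\end{equation}
Since $\cW(K,L)\le\cW(K,\ell)$, Lemma \ref{lemma-EW} gives $\cE(K,L)\le C\kappa$. By \eqref{pi-P} we then have $\|\pi-P\|\le C\kappa L$. Let $\rho\in\cP$ agree with $\pi-P$ on $\omega$. By Poincar\'e's inequality on the cells and \eqref{energy}, $\|\rho-(\pi-P)\|\le C$ and $\|\rho-(\bar\pi-P)\|\le C$. Moreover, $-\Delta u+\nabla\rho=G$ in $\omega$. Using \eqref{E-W} at the scale $L$, and then \eqref{ident} at the scale $\ell$, we obtain
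$$
\aligned
E_L^K(y,y')&=\int(u-KG)\cdot G'-\int(\bar\pi-P)\dv KG'+O(L^{-1})\\
&=E\big((G,\dv u+\ell^{-2}\rho),(G',\dv KG')\big)+O(L^{-1}).
\endaligned
$$
Finally, $\ell\|\dv u\|+\ell\|\dv KG'\|\le C/\Lambda$ and $\ell^{-1}\|\rho\|\le C\Lambda\kappa$. Since $\cE(K,\ell)\le\kappa$, and since we may assume $\Lambda\kappa_0\le1$, \eqref{step3} follows.

\medskip
Combining \eqref{pert} at the scale $L$ with \eqref{step2} and \eqref{step3}, we find that
$$\cE(K+B,L)\le C(\delta+\Lambda\kappa)\kappa.$$
Choose $\delta$ with $C\delta\le1/4$. This fixes $\Lambda$. Then choose $\kappa_0$ with $C\Lambda\kappa_0\le1/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-W}]
Decrease $\kappa_0$ so that $2C_0\kappa_0\le\delta_0$. Apply Theorem \ref{thm-first} with $\kappa=\kappa_0$, $h_0=Jh$ and $\Lambda_0\ge\kappa_0^{-2}$. Let $\ell_k=\Lambda^k\Lambda_0Jh$ and $\kappa_k=2^{-k}\kappa_0$, so that $\ell_k^{-1}\le\kappa_k^2$. By induction, Theorem \ref{thm-step} gives fields $K_k$, constant on the cubes of $\cQ_h$, such that
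$$\cE(K_k,\ell_k)\le\kappa_k,\qquad\|K_{k+1}-K_k\|_\infty\le C_0\kappa_k,\qquad\|K_k-K_0\|_\infty\le\delta_0.$$
They converge uniformly to some $K\in\cK_\lambda$, and $\cE(K,\ell_k)\le C\kappa_k$ by \eqref{pert}. Lemma \ref{lemma-EW} gives $\cW(K,\ell_k)\le C2^{-k}$. Since $\cW(K,\ell)$ is bounded and nonincreasing in $\ell$, the theorem follows with $\alpha=\ln2/\ln\Lambda$.
\end{proof}

\section{Large-scale H\"older and $W^{1,p}$ estimates}\label{sec-L}

In this section and the next, $K$ is given by Theorem \ref{thm-W} with $h=1$. We assume here that $-\Delta u+\nabla\pi=0$, $\dv u=g$ and $u=0$ on $\partial\omega$ in the cubes under consideration. Test the equation with $\zeta^2u$, where $\zeta$ is a cutoff, and apply (H1) to $\zeta u$. For $r\ge1$ and $c\in\R$ this gives
\begin{equation}\label{Cacc}
\|u\|_{H^1(Q(x,r))}\le\frac Cr\big\{\|\pi-c\|_{Q(x,2r)}+\|u\|_{H^1(Q(x,2r))}\big\}+Cr\|g\|_{Q(x,2r)}.
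\end{equation}

\begin{lemma}\label{lemma-app}
Let $Q$ be a cube of side $R\ge C$, and let $1\le\ell\le R$. Then $\bar\pi=P+\phi+\psi$ in $2Q$, where $\dv K\nabla P=0$ and
$$
\aligned
\ell^{-1}\|\phi\|_{2Q}+\|\nabla\psi\|_{2Q}&\le C\ell^{-\alpha}\|u\|_{H^1(4Q)}+CR\|g\|_{4Q},\\
\|\nabla P\|_{2Q}&\le C\|u\|_{H^1(4Q)}+CR\|g\|_{4Q}.
\endaligned
$$
\end{lemma}

\begin{proof}
Let $A=\|u\|_{H^1(4Q)}+R\|g\|_{4Q}$. Let $\chi\in C_0^\infty(3Q)$ be a cutoff equal to $1$ on $2Q$, and put $H=\chi(u+K\nabla\bar\pi)$. Then $\|H\|\le CA$ by Lemma \ref{lemma-P}. Theorem \ref{thm-W}, applied to $\chi(u,\pi-\bar\pi,-\nabla\bar\pi)$, gives
$$\Big|\int H\cdot G\Big|\le C\ell^{-\alpha}A\,N_\ell(G).$$
Let $\phi\in H^1(\R^d)$ solve $\ell^{-2}\phi-\dv K\nabla\phi=-\dv H$, so that $\|\nabla\phi\|\le CA$. Given $f\in L^2$, let $\ell^{-2}\varphi-\dv K\nabla\varphi=\ell^{-2}f$. Then $\ell^{-2}\int\phi f=\int H\cdot\nabla\varphi$. The energy estimates for $\varphi$ and for $\varphi-f$ give
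$$N_\ell(\nabla\varphi)\le C\min\{\ell^{-1}\|f\|,\|\nabla f\|\}.$$
Hence $\|\phi\|\le C\ell^{1-\alpha}A$, and $|\ell^{-2}\int\phi f|\le C\ell^{-\alpha}A\|\nabla f\|$ for $f\in H^1$. In $2Q$ we have $\dv K\nabla(\bar\pi-\phi)=-\ell^{-2}\phi-g$. Let $\psi\in H^1_0(2Q)$ solve the same equation, and put $P=\bar\pi-\phi-\psi$. The stated bounds follow.
\end{proof}

Inserting this decomposition in \eqref{Cacc}, we obtain for $Q(x,2r)\subset2Q$,
\begin{equation}\label{combined}
\aligned
\|u\|_{H^1(Q(x,r))}\le{}&C\|\nabla P\|_{Q(x,2r)}+C\|\nabla\psi\|_{Q(x,2r)}+Cr\|g\|_{Q(x,2r)}\\
&+Cr^{-1}\big\{\|\phi\|_{Q(x,2r)}+\|\pi-\bar\pi\|_{Q(x,2r)}+\|u\|_{H^1(Q(x,2r))}\big\}.
\endaligned
\end{equation}

\begin{proof}[Proof of Theorem \ref{main-2}]
Let $\Phi(r)=r^{1-d/2}\|u\|_{H^1(Q(x_0,r))}$, and let $C\le t\le R/4$. Apply \eqref{combined} with $Q=Q(x_0,t)$, $\ell=t$ and $r=\theta t\ge1$. By the De Giorgi--Nash theorem there is $\gamma_0=\gamma_0(d,\lambda)>0$ such that $\|\nabla P\|_{2\theta Q}\le C\theta^{d/2-1+\gamma_0}\|\nabla P\|_{2Q}$. Thus
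$$\Phi(\theta t)\le(C\theta^{\gamma_0}+C_\theta t^{-\alpha})\Phi(4t)+C_\theta\,t^{2-\frac d2}\|g\|_{Q(x_0,R)}.$$
Fix $0<\gamma<\min(\gamma_0,1/2)$ and choose $\theta$ small. For $t$ above a constant, the coefficient of $\Phi(4t)$ is then at most $\frac12(\theta/4)^\gamma$. Since $2-d/2>\gamma$, iteration gives the first estimate in \eqref{Holder}. The same estimate holds for cubes with centers in $Q(x_0,R/2)$. By Lemma \ref{lemma-P} and Poincar\'e's inequality, the $L^2$ mean oscillation of $\pi$ on such a cube of side $r\ge1$ is at most $C(r/R)^\gamma\Theta$. Summing over dyadic $r$ gives the second estimate.
\end{proof}

We use two real-variable theorems of Shen.
\begin{itemize}
\item[(R1)] \cite[Theorem 3.2]{S07}. Let $2<p<q$ and $0\le\cF\in L^2(2Q^0)$. Suppose that for each cube $Q$ with center in $Q^0$ and side less than $c_0$ times that of $Q^0$, we have $\cF\le R_Q+F_Q$ on $2Q$, where
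$$\Big(\fint_{2Q}|R_Q|^q\Big)^{1/q}\le N\Big(\fint_{8Q}\cF^2\Big)^{1/2},\qquad\Big(\fint_{2Q}|F_Q|^2\Big)^{1/2}\le\delta\Big(\fint_{8Q}\cF^2\Big)^{1/2}.$$
If $\delta$ is small in terms of $d$, $p$, $q$, $c_0$ and $N$, then $(\fint_{Q^0}\cF^p)^{1/p}\le C(\fint_{2Q^0}\cF^2)^{1/2}$.
\item[(R2)] \cite[Theorem 3.1]{S05}. Let $T$ be sublinear and bounded on $L^2(\R^d)$. Suppose that $\cF=|Tf|$ satisfies the last inequality for every cube $Q^0$ and every $f$ vanishing in $4Q^0$. Then $T$ is bounded on $L^{p_1}$ for $2<p_1<p$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{main-3}]
Let $\ell$ be a large constant, and put $\cF(x)=\ell^{-d/2}\|u\|_{H^1(Q(x,\ell))}$. The map $(F,f)\mapsto\cF$ is sublinear. It is bounded on $L^2$ by the energy estimate, and $\cA u+\cA\nabla u\le C_\ell\cF$. By (R2) it suffices to verify the hypothesis of (R1) when $F$ and $f$ vanish in $4Q^0$.

If $Q$ has side at most $8\ell$, then $\sup_{2Q}\cF\le C(\fint_{8Q}\cF^2)^{1/2}$ by Fubini's theorem. We then take $R_Q=\cF$ and $F_Q=0$. Otherwise, apply Lemma \ref{lemma-app} to $\frac32Q$, and use \eqref{combined} with $r=\ell$ and $g=0$. Let $R_Q(x)=C\ell^{-d/2}\|\nabla P\|_{Q(x,2\ell)}$, and let $F_Q$ be $\ell^{-d/2}$ times the sum of the other terms. Note that $\|u\|_{H^1(6Q)}\le C\|\cF\|_{8Q}$. The bound for $R_Q$ follows from Jensen's inequality, \eqref{RH} and a covering argument, with $N$ independent of $\ell$. By Lemmas \ref{lemma-P} and \ref{lemma-app}, the bound for $F_Q$ holds with $\delta=C\ell^{-\alpha}$. We now fix $\ell$ large.
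\end{proof}

\section{The mean value property}\label{sec-MV}

We identify $\ell^2(\Z^d)$ with the functions in $L^2(\R^d)$ that are constant on each $Q_z$. Let $m\ge1$ and $f\in\ell^2(\Z^d)$. By the argument of Lemma \ref{lemma-P}, the functional $\|\nabla\pi\|_{V^*}^2+m^{-2}\|\Pi\pi-f\|^2$ is coercive on $\cP$, where $V$ carries the norm $\|\nabla v\|$. Its minimizer $\pi$, together with some $u\in V$, solves
\begin{equation}\label{T}
-\Delta u+\nabla\pi=0\quad\text{in }\omega,\qquad\int\rho\dv u=m^{-2}\int(f-\Pi\pi)\rho\quad\text{for all }\rho\in\cP.
\end{equation}
Put $T_mf=\Pi\pi$. Then $T_m$ is a symmetric contraction on $\ell^2(\Z^d)$. We compare it with the contraction $R_m=(I-m^2\dv K\nabla)^{-1}$ on $L^2(\R^d)$.

\begin{lemma}\label{lemma-T}
Let $m\ge C$.
\begin{itemize}
\item[(a)] If $\phi$ is bounded and $|\nabla\phi|\le c_0/m$, then $m\|e^\phi u\|+m\|e^\phi\nabla u\|+\|e^\phi\pi\|\le C\|e^\phi f\|$.
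\item[(b)] $\|T_m\Pi-R_m\|_{L^2\to L^2}\le Cm^{-\alpha}$.
\item[(c)] $|(T_mf)_z|\le Cm^{-d/2}\|f\|$, and $|(T_mf)_z-(T_mf)_{z'}|\le C(|z-z'|/m)^\gamma m^{-d/2}\|f\|$.
\end{itemize}
\end{lemma}

\begin{proof}
Test \eqref{T} with $e^{2\phi}u$ and $\rho=(\Pi e^{2\phi})\pi$. This gives
$$\|e^\phi\nabla u\|^2+m^{-2}\|e^\phi\Pi\pi\|^2\le m^{-2}\int e^{2\phi}f\,\Pi\pi+\frac{Cc_0}m\int e^{2\phi}(|u|+|\nabla u|)(|\nabla u|+|\pi|).$$
By (H1) and Lemma \ref{lemma-P}, $\|e^\phi u\|+\|e^\phi(\pi-\Pi\pi)\|\le C\|e^\phi\nabla u\|$. For $c_0$ small the last integral can be absorbed, and (a) follows.

The pair $(u,\pi)$ solves \eqref{IS} with $\ell=m$ and data $(0,m^{-2}(f+\pi-\Pi\pi))$. Since $\|\pi-\Pi\pi\|\le Cm^{-1}\|f\|$ and $\cE(K,m)\le Cm^{-\alpha}$, \eqref{pi-P} gives $\|T_mf-R_mf\|\le Cm^{-\alpha}\|f\|$. Also $\|R_m(I-\Pi)\|=\|(I-\Pi)R_m\|\le C/m$. This proves (b).

Finally, $\|u\|_{H^1}\le Cm^{-1}\|f\|$ and $\|\dv u\|\le Cm^{-2}\|f\|$. So (c) follows from Theorem \ref{main-2} with $R=8m$, together with $\|T_mf\|\le\|f\|$.
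\end{proof}

\begin{proof}[Proof of Theorem \ref{main-4}]
Let $n\ge2$, $A=T_m^n$ and $\ell=m\sqrt n$. We will choose $n$ first, then $m$, and define
\begin{equation}\label{def-a}
a=\sum_{j\ge1}2^{-j}A^j=(I-A/2)^{-1}-I.
\end{equation}
Inequalities between matrices are understood entrywise.

\medskip
\noindent\textbf{Step 1: The upper bound and \eqref{MV}.} By Lemma \ref{lemma-T}(a),
\begin{equation}\label{decay}
|T_m^j(z,z')|\le\min\big\{1,\,C^je^{-c_0|z-z'|/m}\big\}.
\end{equation}
Taking a geometric mean of the two bounds, we get $|A^j(z,z')|\le(3/2)^je^{-c|z-z'|}$ with $c=c(m,n)>0$. This gives the upper bound in \eqref{weights}.

Let $(u,\pi)$ be as in the theorem. By the proof of Lemma \ref{lemma-P}, $\pi$ grows at most polynomially. Let $(u',\pi')$ solve \eqref{T} with $f=1_{Q_z}$. It decays exponentially by Lemma \ref{lemma-T}(a). We may therefore test each system with the solution of the other, and we obtain
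$$m^{-2}\big((I-T_m)\Pi\pi\big)_z=\int\pi'g-\int F\cdot u'.$$
The choice $u=0$, $\pi=1$ shows that $T_m1=1$, so the rows of $a$ sum to $1$. Since
$$I-a=(I+a)(I+T_m+\dots+T_m^{n-1})(I-T_m),$$
the estimate \eqref{MV} follows.

\medskip
\noindent\textbf{Step 2: The matrix $A$ is almost positive.} We have
$$R_m^n=\int_0^\infty e^{tm^2\dv K\nabla}\,\frac{t^{n-1}e^{-t}}{(n-1)!}\,dt.$$
By Aronson's lower bound for the heat kernel \cite{Ar}, the kernel of $R_m^n$ is nonnegative, and is at least $4c_1\ell^{-d}$ for $|x-y|\le2\ell$. Here $c_1>0$ is independent of $m$ and $n$. Let
$$A_0(z,z')=c_1\ell^{-d}1_{\{|z-z'|\le\ell\}},$$
and decrease $c_1$ so that the operator norm of $A_0$ is at most $1/4$.

By Lemma \ref{lemma-T}(c) and the identity $A=T_mT_m^{n-2}T_m$, the entry $A(z,z')$ changes by at most $C\theta^\gamma m^{-d}$ when $z$ and $z'$ move by $C\theta m$. By Lemma \ref{lemma-T}(b), $\|A\Pi-R_m^n\|\le Cnm^{-\alpha}$. Average over two cubes of side $\lceil\theta m\rceil$ that contain $z$ and $z'$, with $\theta=m^{-\alpha/(d+\gamma)}$. For large $m$ we obtain
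$$A(z,z')\ge4A_0(z,z')-Cn\,m^{-d-\alpha_1},\qquad\text{where }\alpha_1=\frac{\alpha\gamma}{d+\gamma}.$$
Thus $A\ge2A_0$ for $|z-z'|\le\ell$ if $m$ is large. For the other entries we take a geometric mean of the error term with the second bound in \eqref{decay}. This gives
\begin{equation}\label{A-low}
A\ge2A_0-Z,\qquad Z(z,z')=C_n\,m^{-\alpha_1/2}\,\ell^{-d}e^{-c_2\sqrt n|z-z'|/\ell},
\end{equation}
where $c_2>0$ is independent of $m$ and $n$.

\medskip
\noindent\textbf{Step 3: The matrix $a$ is positive.} Join $z$ to $z'$ by a chain of at most $C(1+|z-z'|/\ell)$ balls of radius $\ell/4$. This shows that
\begin{equation}\label{chain}
\sum_{j\ge1}(A_0/4)^j(z,z')\ge c\,\ell^{-d}e^{-C_3|z-z'|/\ell},
\end{equation}
with $c$ and $C_3$ independent of $m$ and $n$. Choose $n$ with $c_2\sqrt n\ge C_3$. Then choose $m$ so large that $Z\le\sum_{j\ge1}(A_0/4)^j$. Let $\Gamma=\sum_{j\ge0}(A_0/2)^j$. Then
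$$Z\Gamma\le\sum_{k\ge1}\Big(\sum_{j=1}^k2^{-j}\Big)(A_0/2)^k\le\Gamma-I\qquad\text{and}\qquad A_0\Gamma=2(\Gamma-I).$$
By \eqref{A-low}, the matrix $H=\frac12(A-A_0)\Gamma$ is therefore nonnegative. Its operator norm is at most $\frac12\cdot\frac54\cdot\frac87<1$. Since $I-A/2=(I-H)\Gamma^{-1}$, we conclude that
$$(I-A/2)^{-1}=\Gamma\sum_{j\ge0}H^j\ge\Gamma.$$
Hence $a\ge\Gamma-I$, and \eqref{chain} gives the lower bound in \eqref{weights}.
\end{proof}

\section{Perforated domains and a counterexample}\label{sec-ex}

The media of \cite{RS} have the form
\begin{equation}\label{RS}
\omega=\R^d\setminus\bigcup_{z\in\Z^d}\e\big(z+x_z+\eta\overline{Y_z}\big),
\end{equation}
where $x_z\in Q(0,1/2)$ and $0<\eta<1/2$. The $Y_z$ are domains with connected and uniformly $C^1$ boundaries such that $B(0,c_0)\subset Y_z\subset B(0,1/8)$. We translate $\omega$ so that the cells $Q(\e z,\e)$ become the cubes of $\cQ_\e$. The proof of the next lemma uses the restriction operator of Tartar and Allaire \cite{T,A2}.

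\begin{lemma}\label{lemma-RS}
The set \eqref{RS} is a porous medium at scale $\sigma=\e\lceil\sigma_\e/\e\rceil$, with $M$ independent of $\e$ and $\eta$.
\end{lemma}

\begin{proof}
Condition (H1) follows from \cite[Lemma 2.1]{RS}, and the volume bound in (H2) is clear. Let $Q\in\cQ_\sigma$, and let $g$ be as in (H2). Choose $v\in H^1_0(3Q;\R^d)$ with $\dv v=g$ and $\|\nabla v\|+\sigma^{-1}\|v\|\le C\|g\|$. It suffices to find, for each $\e$-cell $S\subset3Q$, a divergence-free $v_S\in H^1_0(S;\R^d)$ that equals $v$ on the hole and satisfies
\begin{equation}\label{vS}
\|\nabla v_S\|\le C\big\{\|\nabla v\|_S+\sigma^{-1}\|v\|_S\big\}.
\end{equation}
The field $v-\sum_Sv_S$ then has the properties required in (H2).

Place the origin at the center of the hole. Let $t=\e\eta$, and let $b$ be the mean of $v$ on $B(0,t/4)$. Note that $\dv v=0$ in the hole. A cutoff, followed by Bogovskii's operator on the fluid part of $B(0,t/4)$, extends $v-b$ from the hole to a divergence-free field in $H^1_0(B(0,t/4))$. Its gradient has norm at most $C\|\nabla v\|_S$.

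Next let $\mu=\e^d\sigma_\e^{-2}$. The constant $b$ extends from $B(0,t/8)$ to a divergence-free field in $H^1_0(B(0,\e/4))$ with Dirichlet integral at most $C\mu|b|^2$. To obtain it, take the curl of a linear potential multiplied by a cutoff. The cutoff is at scale $t$ if $d=3$ and is logarithmic if $d=2$. Summing over dyadic balls gives $\mu|b-\fint_Sv|^2\le C\|\nabla v\|_S^2$, and $\mu|\fint_Sv|^2\le\sigma_\e^{-2}\|v\|_S^2$. The sum of the two extensions therefore satisfies \eqref{vS}.
\end{proof}

\begin{thm}\label{thm-counter}
For each $p>2$ there is a medium of the form \eqref{RS}, with $\e=1$, $x_z=0$ and spherical holes of two sizes, in which \eqref{CZ} fails, even for $f=0$.
\end{thm}

\begin{proof}
Use holes of one radius when $z_1z_2>0$, and of another radius otherwise. By cubic symmetry, the two periodic arrays have scalar permeabilities $k_1$ and $k_2$. The permeability of such an array tends to infinity as its radius tends to zero. This follows by using $b$ minus its extension from the last proof as a test field in the cell problem. We may thus make $k_1/k_2$ as large as we like. Let $k(x)=k_1$ if $x_1x_2>0$, and $k(x)=k_2$ otherwise.

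By Kellogg's construction \cite{Ke}, the equation $\dv k\nabla P_0=0$ has a solution $P_0(x_1,x_2)\not\equiv0$ that is homogeneous of degree $\nu\in(0,1)$, with piecewise smooth angular part. Moreover, $\nu\to0$ as $k_1/k_2\to\infty$. Choose the radii so that $p_1=2/(1-\nu)<p$. Then $\nabla P_0$ is locally in $L^{p_2}$ for every $p_2<p_1$, but is not locally in $L^{p_1}$.

Suppose that \eqref{CZ} holds. Let $F\in C_0^\infty(\R^d;\R^d)$, and let $(u_n,\pi_n)$ solve \eqref{Stokes} in $\omega/n$ with $\sigma=1/n$. Along a subsequence, $u_n\rightharpoonup U$ and $F-\nabla\bar\pi_n\rightharpoonup\xi=F-\nabla P$ in $L^2(\R^d)$. We have $\dv U=0$, and the rescaled form of \eqref{CZ} gives $\|U\|_{L^p}\le C\|F\|_{L^p}$. In a cube inside one of the four quadrants, the periodic cell solutions form bounded sequences of Stokes fields with limits $(ka,a)$, $a\in\R^d$. Hence $U=k\xi$ by \eqref{recip}. By density and interpolation, the solution of $\dv k\nabla P=\dv kF$ with $\nabla P\in L^2(\R^d)$ therefore satisfies $\nabla P\in L^{p_1}$ whenever $F\in L^2\cap L^{p_1}$.

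Let $\chi\in C_0^\infty(\R^d)$ be equal to $1$ near the origin. The function $k\nabla P_0\cdot\nabla\chi$ has compact support and integral zero. It is thus the divergence of a compactly supported field $b$ that lies in $W^{1,p_2}$ for all $p_2<p_1$, and so in $L^{p_1}$. Then $P=\chi P_0$ solves the equation above with $F=P_0\nabla\chi+b/k\in L^2\cap L^{p_1}$. This contradicts $\nabla P_0\notin L^{p_1}$ near the origin.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{ADM} G. Acosta, R. G. Dur\'an and M. A. Muschietti, \emph{Solutions of the divergence operator on John domains}, Adv. Math. 206 (2006), 373--401.

\bibitem{A1} G. Allaire, \emph{Homogenization of the Stokes flow in a connected porous medium}, Asymptotic Anal. 2 (1989), 203--222.

\bibitem{A2} G. Allaire, \emph{Homogenization of the Navier--Stokes equations in open sets perforated with tiny holes, I and II}, Arch. Rational Mech. Anal. 113 (1991), 209--298.

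\bibitem{AS} S. N. Armstrong and C. K. Smart, \emph{Quantitative stochastic homogenization of convex integral functionals}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 423--481.

\bibitem{Ar} D. G. Aronson, \emph{Bounds for the fundamental solution of a parabolic equation}, Bull. Amer. Math. Soc. 73 (1967), 890--896.

\bibitem{AL} M. Avellaneda and F.-H. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. 40 (1987), 803--847.

\bibitem{BK} A. Yu. Beliaev and S. M. Kozlov, \emph{Darcy equation for random porous media}, Comm. Pure Appl. Math. 49 (1996), 1--34.

\bibitem{CHP} E. Chung, J. Hu and S.-M. Pun, \emph{Convergence of the CEM-GMsFEM for Stokes flows in heterogeneous perforated domains}, arXiv:2007.03237.

\bibitem{CM} M. Costabel and A. McIntosh, \emph{On Bogovski\u\i\ and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains}, Math. Z. 265 (2010), 297--320.

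\bibitem{Fa} I. Fatt, \emph{The network model of porous media}, Trans. AIME 207 (1956), 144--181.

\bibitem{GP} D. Gallistl and D. Peterseim, \emph{Computation of quasi-local effective diffusion tensors and connections to the mathematical theory of homogenization}, Multiscale Model. Simul. 15 (2017), 1530--1552.

\bibitem{Gi} A. Giunti, \emph{Derivation of Darcy's law in randomly punctured domains}, arXiv:2101.01046.

\bibitem{Gr} K. Gr\"oger, \emph{A $W^{1,p}$-estimate for solutions to mixed boundary value problems for second order elliptic differential equations}, Math. Ann. 283 (1989), 679--687.

\bibitem{JLP} W. Jing, Y. Lu and C. Prange, \emph{Unified quantitative analysis of the Stokes equations in dilute perforated domains via layer potentials}, arXiv:2409.16960.

\bibitem{Ke} R. B. Kellogg, \emph{On the Poisson equation with intersecting interfaces}, Applicable Anal. 4 (1974/75), 101--129.

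\bibitem{LA} R. Lipton and M. Avellaneda, \emph{Darcy's law for slow viscous flow past a stationary array of bubbles}, Proc. Roy. Soc. Edinburgh Sect. A 114 (1990), 71--79.

\bibitem{L} A. Lozinski, \emph{Quantitative homogenization of Stokes flow in a perforated domain under low regularity of data and geometry}, arXiv:2611.21037.

\bibitem{MM} E. Maru\v si\'c-Paloka and A. Mikeli\'c, \emph{An error estimate for correctors in the homogenization of the Stokes and the Navier--Stokes equations in a porous medium}, Boll. Un. Mat. Ital. A (7) 10 (1996), 661--671.

\bibitem{Ma} N. Masmoudi, \emph{Some uniform elliptic estimates in a porous medium}, C. R. Math. Acad. Sci. Paris 339 (2004), 849--854.

\bibitem{Me} N. G. Meyers, \emph{An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations}, Ann. Scuola Norm. Sup. Pisa 17 (1963), 189--206.

\bibitem{MT} F. Murat and L. Tartar, \emph{$H$-convergence}, in Topics in the Mathematical Modelling of Composite Materials, Birkh\"auser, 1997, 21--43.

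\bibitem{RS} R. Righi and Z. Shen, \emph{Dirichlet problems in perforated domains}, arXiv:2402.13021.

\bibitem{S05} Z. Shen, \emph{Bounds of Riesz transforms on $L^p$ spaces for second order elliptic operators}, Ann. Inst. Fourier 55 (2005), 173--197.

\bibitem{S07} Z. Shen, \emph{The $L^p$ boundary value problems on Lipschitz domains}, Adv. Math. 216 (2007), 212--254.

\bibitem{S-rate} Z. Shen, \emph{Sharp convergence rates for Darcy's law}, arXiv:2011.14169.

\bibitem{S-reg} Z. Shen, \emph{Compactness and large-scale regularity for Darcy's law}, arXiv:2104.05074.

\bibitem{S-unif} Z. Shen, \emph{Uniform estimates for Dirichlet problems in perforated domains}, arXiv:2208.12198.

\bibitem{S-mult} Z. Shen, \emph{Darcy's law for porous media with multiple microstructures}, arXiv:2211.16303.

\bibitem{T} L. Tartar, \emph{Incompressible fluid flow in a porous medium: convergence of the homogenization process}, appendix to E. S\'anchez-Palencia, Non-Homogeneous Media and Vibration Theory, Lecture Notes in Physics 127, Springer, 1980.

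\bibitem{W} S. Wolf, \emph{Homogenization of the Stokes system in a non-periodically perforated domain}, arXiv:2101.04382.

\end{thebibliography}

\end{document}
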